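# The exponent five in the supercritical Lane–Emden equation: the Lin–Ni conjecture and radial symmetry in ℝ³

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lin–Ni conjecture for every exponent $p>5$, in every dimension and on every compact manifold with or without boundary. The threshold cannot be lowered: in each dimension $n\ge4$ the conjecture fails in the ball and on the sphere for all $p$ slightly below $5$. The main tool is a universal energy bound for positive solutions of $-\Delta u=u^p$ with $p>5$. This bound also implies that all positive solutions in $\mathbb R^3$ are radial, with no assumption at infinity.

## 1. Introduction

Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $n\ge3$, possibly with boundary. The main example is the closure of a smooth bounded domain of $\mathbb R^n$. For $p>1$ and $\lambda>0$ consider classical solutions of
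$$-\Delta u+\lambda u=u^p,\quad u>0\ \text{ in }M,\qquad \partial_\nu u=0\ \text{ on }\partial M.\tag{1.1}$$
By the Lin–Ni conjecture [LN] for the exponent $p$ we mean the assertion that, for small $\lambda$, the only solution is the constant $\lambda^{1/(p-1)}$. Brezis and Li [BL] study the same question on closed manifolds. Write $p_m=\frac{m+2}{m-2}$.

### Previous results

- For $p<p_n$ the conjecture holds in every smooth bounded domain (Lin–Ni–Takagi [LNT]).
- For $p=p_n$ it holds in convex domains of $\mathbb R^3$ (Zhu [Zhu], Wei–Xu [WX]). It also holds for bounded-energy solutions in mean convex domains when $n=3$ or $n\ge7$ (Druet–Robert–Wei [DRW]). It fails in general [AY, RW]. In particular, Wang–Wei–Yan [WWY] disproved it in certain nonconvex domains for all $n\ge3$, and in balls for $n\ge4$.
- For $p>p_n$, Lin and Ni [LN] proved it for radial solutions in a ball. I know of no earlier proof or counterexample for unrestricted solutions, even in a ball.

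A closely related problem is the classification of positive solutions of
$$-\Delta u=u^p.\tag{1.2}$$
In $\mathbb R^n$ there are none if $p<p_n$ (Gidas–Spruck [GS]), and all are radial if $p=p_n$ (Caffarelli–Gidas–Spruck [CGS]). For $p_n<p<p_{n-1}$, where $p_2=\infty$, Zou [Zou] proved radial symmetry under the assumption $u=O(|x|^{-2/(p-1)})$ at infinity. Bidaut-Véron and Véron [BV] described supercritical isolated singularities under the same assumption at the origin. Pacard's regularity theory [P] assumes a bound on the energy.

### New results

**Theorem 1.** Let $p>5$. There is $\lambda_0=\lambda_0(M,g,p)>0$ such that for $0<\lambda<\lambda_0$ the only solution of (1.1) is constant.

Together with [LNT] and [WWY], this settles dimension three: *the conjecture holds for all smooth bounded domains of $\mathbb R^3$ if and only if $p\ne5$.*

**Theorem 2.** For each integer $m\ge3$ there is $\delta_m>0$ with the following property. Let $n>m$ and $p_m-\delta_m<p<p_m$, and let $M$ be the closed unit ball of $\mathbb R^n$ or the round sphere $S^n$. Then for every $\lambda>0$, problem (1.1) has a sequence of solutions whose maxima tend to infinity.

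These exponents are supercritical. Since $p_3=5$, the number $5$ in Theorem 1 cannot be lowered in any dimension. For $n\ge4$, the remaining exponents in $(p_n,5]$ are not decided here.

**Theorem 3.** Let $n\ge3$ and $p>5$. There are $C,\varepsilon>0$, depending only on $n$ and $p$, such that every positive solution $u\in C^2(B_2)$ of (1.2) satisfies
$$\int_{B_1}\big(|\nabla u|^2+u^{p+1}\big)\le C.$$
If moreover $\inf_{B_1}u\le\varepsilon$, then $\sup_{B_1}u\le C\inf_{B_1}u$.

Throughout the paper,
$$\beta=\frac2{p-1},\qquad \alpha=2+2\beta=(p+1)\beta,\qquad\text{so that}\quad \frac1\alpha=\frac12-\frac1{p+1}.$$
Thus $p=p_m$ means $\alpha=m$, and $p>5$ means $\alpha<3$.

**Theorem 4.** Let $n=3$ and $p>5$.

(a) Every positive solution $u\in C^2(\mathbb R^3)$ of (1.2) is radially symmetric about some point.

(b) A positive $C^2$ solution of (1.2) in $B_1\setminus\{0\}$ either extends smoothly across $0$, or satisfies $|x|^\beta u(x)\to(\beta(1-\beta))^{1/(p-1)}$ as $x\to0$.

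Part (a) completes, for all $p>1$, the classification in $\mathbb R^3$ begun in [GS, CGS].

### Method and credit

Zhang [Z] studies (1.1) with large $p$. He divides out a rotation group to obtain a weighted equation in two variables. A Lyapunov–Schmidt reduction then places spikes at boundary extrema of the weight. The resulting solutions concentrate along submanifolds of codimension two.

Our proofs fall into two parts.

- Theorem 2 follows the same scheme with a different profile. The profile decays in $m$ variables and is periodic in one more. We obtain it by bifurcation in the manner of Dancer [D], with $p$ as an additional unknown. As in [WWY], the large parameter is the number of periods.
- Theorems 1, 3 and 4 rest on a dimension estimate. When $p>5$, a limiting energy measure cannot concentrate in codimension greater than two. But if the energy is much larger than the mass $\int u^p$, scaling forces it onto a thinner set.

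Passing to the limit in the stress-energy tensor is a classical device. See Ambrosio–Soner [AS], Wang–Wei [WW] for (1.2) with bounded energy, and [SE] for the Liouville equation. Lemma 2.1 adapts [P] to Lipschitz coefficients, and Lemma 2.2 is a simple relative of the dimension estimates in [ADHR]. We prove both. The main new step is Proposition 2.3.

## 2. The mass controls the energy

In Sections 2–4 we assume $p>5$. In this section constants depend only on $n$ and $p$.

For a ball $B$ and $0<\ell\le1/2$, we write $u\in\mathcal S(\ell)$ on $B$ if $u\in C^2(\overline B)$ is positive and
$$-\operatorname{div}(A\nabla u)+\lambda au=au^p,\qquad \|A-I\|_{W^{1,\infty}}+\|a-1\|_{W^{1,\infty}}+|\lambda|\le\ell,$$
where $A$ is a field of symmetric matrices. The rescalings $u_{x,r}(y)=r^\beta u(x+ry)$ with $r\le1$ preserve this class. Put
$$e(u)=|\nabla u|^2+u^{p+1}+u^2,\qquad \Theta(x,r)=\int_{B_1}e(u_{x,r})\ \ge\ r^{\alpha-n}\int_{B_r(x)}e(u).$$
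For fixed $u$, we have $\Theta(x,r)\to0$ as $r\to0$, uniformly in $x$.

Let $R_u(w)=\int(\nabla u\cdot\nabla w-u^pw)$. For a smooth function $\phi$ and a smooth vector field $X$, both compactly supported in $B$,
$$\begin{aligned}R_u(\phi u)&=\int\phi(|\nabla u|^2-u^{p+1})+u\nabla u\cdot\nabla\phi,\\ R_u(X\cdot\nabla u)&=\int DX(\nabla u,\nabla u)-\Big(\frac{|\nabla u|^2}2-\frac{u^{p+1}}{p+1}\Big)\operatorname{div}X.\end{aligned}\tag{2.1}$$
If $u\in\mathcal S(\ell)$, then
$$|R_u(\phi u+X\cdot\nabla u)|\le C\ell\,(\|\phi\|_{C^1}+\|X\|_{C^1})\int_Be(u).\tag{2.2}$$
Indeed, the equation gives $R_u(w)=\int(I-A)\nabla u\cdot\nabla w+(a-1)u^pw-\lambda auw$. Only two terms are not directly bounded by the right side of (2.2), namely $\frac12(I-A)^{ij}X\cdot\nabla(u_iu_j)$ and $\frac{a-1}{p+1}X\cdot\nabla u^{p+1}$. One integration by parts handles both.

**Lemma 2.1.** There is $\varepsilon_0>0$ such that, if $u\in\mathcal S(\varepsilon_0)$ on $B_1$ and $\int_{B_1}e(u)\le\varepsilon_0$, then
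$$\sup_{B_{1/2}}u\le C,\qquad \int_{B_{1/4}}|\nabla u|^2\le C\int_{B_{1/2}}u^2.$$

*Proof.* Assume the hypotheses with a small $\varepsilon$ in place of $\varepsilon_0$.

*Step 1.* Suppose that $A(0)=I$ and $a(0)=1$. We show that the finite number $T=\sup_{0<r\le1}\Theta(0,r)$ tends to $0$ with $\varepsilon$, uniformly in $u$.

Let $\phi=\chi^2$, where $\chi\in C_c^\infty(B_1)$ is radial, nonincreasing, and equal to $1$ on $B_{1/2}$. Then $\nabla\phi=-\psi y$ with $0\le\psi\le C\phi^{1/2}$. Let $v=u_{0,r}$, which belongs to $\mathcal S(C\varepsilon r)$ on $B_1$. A dot denotes $r\partial_r$, so $\dot v=\beta v+y\cdot\nabla v$. Define
$$D=\int\phi|\nabla v|^2,\quad P=\int\phi v^{p+1},\quad H=\int\psi v^2,\quad E=\frac D2-\frac P{p+1}+\frac\beta2H.$$
Direct computation gives
$$\dot E=\int\psi\dot v^2+R_v(\phi\dot v),\qquad E=\frac P\alpha+\frac{\dot H}4+\frac12R_v(\phi v).$$
By (2.2), both $R_v$ terms are $O(\varepsilon rT)$. Set $\delta=\varepsilon(1+T)$. Integrating the first identity from $r$ to $1$ and using the second, we obtain
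$$E\le C\delta,\qquad \frac P\alpha+\frac{\dot H}4\le C\delta\qquad(0<r\le1).\tag{2.3}$$

Hölder's inequality gives $H\le CP^\gamma$, where $\gamma=2/(p+1)<1/2$. Since $H(0+)=0$, the function $H$ attains its maximum on $(0,1]$ at a point where $\dot H\ge0$. At that point $P\le C\delta$. Hence $H\le C\delta^\gamma$ everywhere.

Now integrate (2.3) over $[r/2,r]$ with respect to $ds/s$, and use $D\le2E+P$. We find $s\in[r/2,r]$ with $D(s)+P(s)\le C(\delta+\delta^\gamma)$. By Hölder's inequality again, $\Theta(0,r/4)\le C(\delta+\delta^{\gamma^2})$. Also $\Theta(0,r)\le C\varepsilon$ for $r\ge1/4$. Thus $T\le C\varepsilon^{\gamma^2}(1+T)$, which proves the claim.

*Step 2.* For $|x|\le3/4$, change variables by $y\mapsto x+\frac18(A(x)/a(x))^{1/2}y$, multiply $u$ by $8^{-\beta}$, and divide the equation by $a(x)$. Step 1 then applies. It shows that $\Theta(x,r)\to0$ with $\varepsilon$, uniformly for $|x|\le3/4$ and $r\le1/4$.

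Let $x$ maximize $(3/4-|x|)^\beta u(x)$ on $\overline B_{3/4}$, and put $d=3/4-|x|$ and $r=u(x)^{-1/\beta}$. If $r\le d/3$, then $u_{x,r}(0)=1$ and $u_{x,r}\le(3/2)^\beta$ on $B_1$. The interior gradient estimate then gives $\Theta(x,r)\ge c>0$, which is impossible for small $\varepsilon$. Hence $d^\beta u(x)\le3^\beta$, and so $u\le12^\beta$ on $B_{1/2}$. The second assertion is now Caccioppoli's inequality. ∎

**Lemma 2.2.** Let $\mu$ be a Radon measure on an open subset of $\mathbb R^n$. Let $S$ be a bounded Borel field of symmetric matrices, of rank at least $n-2$ almost everywhere, such that $\int S:DX\,d\mu=0$ for all $X\in C_c^\infty$. Then for each $\eta>0$ and $\mu$-almost every $x$,
$$\mu(B_r(x))=O(r^{n-2-\eta})\quad\text{as }r\to0.$$

*Proof.* Let $x\in\operatorname{spt}\mu$ be a $\mu$-Lebesgue point of $S$. Consider the probability measures $\mu(x+r\,\cdot)/\mu(B_r(x))$ on $B_1$. Any weak limit $\mu_0$ as $r\to0$ has mass at most $1$ and satisfies $S(x)\nabla\mu_0=0$ in $B_1$. So, within $B_1$, it is invariant under translations in an $(n-2)$-dimensional subspace.

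For $\rho<1/4$, the ball $B_1$ contains at least $c\rho^{2-n}$ disjoint translates of $\overline B_\rho$ along this subspace. Hence $\mu_0(\overline B_\rho)\le C\rho^{n-2}$. Fix $\rho$ with $C\rho^\eta<1$. Then $\mu(B_{\rho r}(x))\le\rho^{n-2-\eta}\mu(B_r(x))$ for all small $r$, and iteration finishes the proof. ∎

**Proposition 2.3.** There are $\ell_0\in(0,\varepsilon_0]$ and $C_0$ such that every $u\in\mathcal S(\ell_0)$ on $B_4$ satisfies
$$\int_{B_1}e(u)\le\max\Big\{\varepsilon_0,\ C_0\Big(\int_{B_4}u^p\Big)^{p+2}\Big\}.$$

*Proof.* Call $(x,r)$ admissible if $r>0$ and $|x|+4r\le4$. For such pairs put
$$\mathcal M(x,r)=\int_{B_4}u_{x,r}^p=r^{\beta+2-n}\int_{B_{4r}(x)}u^p.$$
If the proposition fails, there are $u_k\in\mathcal S(1/k)$ for which $\Theta_k:=\Theta(0,1)$ and $\mathcal M_k:=\mathcal M(0,1)$ satisfy
$$\Theta_k\ge\varepsilon_0,\qquad\Theta_k\ge k\,\mathcal M_k^{p+2}.\tag{2.4}$$

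*Step 1: choice of scale.* For fixed $k$, the admissible pairs with $\Theta\ge\varepsilon_0$ form a nonempty compact set. Maximize $\Theta/\mathcal M^{p+2}$ on this set, and replace $u_k$ by its rescaling at a maximizer. Then (2.4) still holds. In addition, every admissible pair satisfies
$$\Theta(x,r)<\varepsilon_0\qquad\text{or}\qquad\frac{\Theta(x,r)}{\Theta_k}\le\Big(\frac{\mathcal M(x,r)}{\mathcal M_k}\Big)^{p+2}.\tag{2.5}$$
For $r=1/2$ and $|x|\le2$, either alternative gives $\Theta(x,1/2)\le C\Theta_k$. A covering argument, Hölder's inequality and (2.4) yield
$$\int_{B_2}e(u_k)\le C\Theta_k,\qquad \int_{B_4}u_k^2\le C(\Theta_k/k)^{\frac2{p(p+2)}}=o(\Theta_k).\tag{2.6}$$

*Step 2: limit measures.* Along a subsequence,
$$\frac{|\nabla u_k|^2}{\Theta_k}\rightharpoonup\mu,\quad\frac{\nabla u_k\otimes\nabla u_k}{\Theta_k}\rightharpoonup N\mu\ \text{ in }B_2,\qquad\frac{u_k^p}{\mathcal M_k}\rightharpoonup\nu\ \text{ in }\overline B_4.$$
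Here $N$ is symmetric and nonnegative, with trace $1$. By (2.2), (2.6) and the first identity in (2.1), we also have $u_k^{p+1}/\Theta_k\rightharpoonup\mu$. Hence $e(u_k)/\Theta_k\rightharpoonup2\mu$, and $\mu(\overline B_1)\ge1/2$. The second identity in (2.1) gives
$$\int\Big(N-\frac1\alpha I\Big):DX\,d\mu=0\qquad\text{for all }X\in C_c^\infty(B_2;\mathbb R^n).$$
Since $\alpha<3$, at most two eigenvalues of $N$ can equal $1/\alpha$. So Lemma 2.2 applies to $\mu$. This is the essential use of $p>5$.

*Step 3: comparison of $\mu$ and $\nu$.* Fix $x\in\overline B_1\cap\operatorname{spt}\mu$ and $r\le1/2$. Suppose the first alternative in (2.5) held for infinitely many $k$. Then Lemma 2.1 and (2.6) would give $\mu(B_{r/4}(x))=0$, which is false. So the second alternative holds for large $k$, and in the limit
$$r^{\alpha-n}\mu(B_r(x))\le\Big(r^{\beta+2-n}\,\nu(\overline B_{4r}(x))\Big)^{p+2}.\tag{2.7}$$

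*Step 4: contradiction.* Fix $0<\eta<\beta/(p+2)$. By Besicovitch's differentiation theorem, Lebesgue measure and $\nu$ have finite derivatives with respect to $\mu$ at $\mu$-almost every point. Combining this with Lemma 2.2, we can choose $x\in\overline B_1\cap\operatorname{spt}\mu$ such that, for small $r$,
$$\mu(B_r(x))\ge c_xr^n,\qquad\nu(\overline B_{4r}(x))\le C_xr^{n-2-\eta}.$$
Then (2.7) gives $r^\alpha=O(r^{(\beta-\eta)(p+2)})$ as $r\to0$. This is false, because $(\beta-\eta)(p+2)>(p+1)\beta=\alpha$. ∎

Proposition 2.3 and Lemma 2.1 give at once:

**Corollary 2.4.** There is $\varepsilon_1>0$ such that, if $u\in\mathcal S(\ell_0)$ on $B_4$ and $\int_{B_4}u^p\le\varepsilon_1$, then $u\le C$ on $B_{1/2}$.

## 3. Proofs of Theorems 1 and 3

*Proof of Theorem 1.* Around each point of $M$ choose coordinates with $g_{ij}(0)=\delta_{ij}$. At a boundary point use Fermi coordinates, and reflect $g$ and $u$ evenly. The reflected metric is Lipschitz, and the reflected solution is $C^2$ by the Neumann condition.

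With $a=\sqrt{\det g}$ and $A=ag^{-1}$, we have $u_{0,r}\in\mathcal S(\ell_0)$ on $B_4$, for some $r>0$ independent of $u$ and of $\lambda\le1$. Finitely many of the corresponding balls $B_{r/2}$ cover $M$.

Integrating (1.1) gives $\int u^p=\lambda\int u$, and hence $\int u^p\le|M|\lambda^{p/(p-1)}$. For small $\lambda$, Corollary 2.4 therefore gives $u\le C$ on $M$, and elliptic estimates give $|\nabla u|\le C$. Since $\int u^p\to0$, it follows that $\|u\|_\infty\to0$ as $\lambda\to0$, uniformly over all solutions.

Let $\bar u$ be the mean of $u$, and let $\lambda_1$ be the first positive Neumann eigenvalue of $M$. Testing (1.1) with $u-\bar u$ gives
$$\lambda_1\int(u-\bar u)^2\le\int|\nabla u|^2\le\int(u^p-\bar u^p)(u-\bar u)\le p\|u\|_\infty^{p-1}\int(u-\bar u)^2.$$
So $u\equiv\bar u$ for small $\lambda$. ∎

*Proof of Theorem 3.* Put $\iota=\inf_{B_1}u$. The Dirichlet Green function of $B_{7/4}$ has a positive lower bound on $B_1\times B_{3/2}$. Hence
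$$|B_1|\,\iota^p\le\int_{B_{3/2}}u^p\le C\iota.$$
Thus $\iota\le C$ and $\int_{B_{3/2}}u^p\le C$. Applying Proposition 2.3 to $u_{x,1/16}$ for $|x|\le5/4$ gives the energy bound. If $\iota$ is small, Corollary 2.4 gives $u\le C$ on $B_{5/4}$. The Harnack inequality for the linear operator $-\Delta-u^{p-1}$ then finishes the proof. ∎

## 4. Proof of Theorem 4

Let $n=3$, $\kappa=\beta(1-\beta)$ and $L=\kappa^{1/(p-1)}$. Note that $\beta<1/2$.

**Lemma 4.1.** Let $u>0$ solve (1.2) in a punctured neighbourhood of $0$, or outside a ball. As $x\to0$, respectively $|x|\to\infty$, the function $|x|^\beta u$ tends to $0$ or to $L$, and $|\nabla u|=O(|x|^{-1-\beta})$.

*Proof.* For $\theta\in S^2$, the function $w(t,\theta)=e^{\beta t}u(e^t\theta)$ satisfies
$$w_{tt}+(1-2\beta)w_t+\Delta_{S^2}w-\kappa w+w^p=0$$
on a half-cylinder. By Theorem 3 and scaling, $w$ is bounded in $H^1\cap L^{p+1}$ on $(t-1,t+1)\times S^2$, uniformly for large $|t|$. The function
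$$\mathcal H(t)=\int_{S^2}\Big(\frac{|\nabla_\theta w|^2-w_t^2+\kappa w^2}2-\frac{w^{p+1}}{p+1}\Big)$$
satisfies $\mathcal H'=(1-2\beta)\int_{S^2}w_t^2$. It is monotone and has bounded averages on unit intervals, so it is bounded. Thus $w_t$ is square integrable on the end of the cylinder.

Let $t_k$ tend to that end. By Rellich's theorem and the $L^{p+1}$ bound, a subsequence of $w(t_k+\cdot,\cdot)$ converges in $L^p((-1,1)\times S^2)$. The limit is a function $f(\theta)$ independent of $t$. So $u_k=u_{0,e^{t_k}}$ converges in $L^p$, near the unit sphere, to $u_\infty=|x|^{-\beta}f(x/|x|)$. For $|x|=1$ and small $r$, integration in polar coordinates gives
$$r^{\beta-1}\int_{B_{4r}(x)}u_\infty^p\le Cr^\beta\int_{S^2}f^p.$$
Fix $r$ so that the right side is less than $\varepsilon_1/2$. Corollary 2.4 then bounds $u_k$ on the unit sphere, uniformly for large $k$. Since $(t_k)$ was arbitrary, $w$ is bounded on the end.

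Elliptic estimates now give the gradient bound. They also show that the subsequential convergence above holds locally in $C^2$, so $f\ge0$ solves $-\Delta_{S^2}f+\kappa f=f^p$. By [BV, Theorem 6.1], a positive solution of this equation on $S^2$ is constant whenever $p>1$ and $0<(p-1)\kappa<2$. Here $(p-1)\kappa=2(1-\beta)<2$. Together with the strong maximum principle, this gives $f\equiv0$ or $f\equiv L$. The set of limits is connected, so it is a single point. ∎

*Proof of (b).* Suppose the limit in Lemma 4.1 is $0$, so that $u^{p-1}=o(|x|^{-2})$. Fix $0<\eta<1/(2p)$. Near $0$, both $|x|^{-\eta}$ and $|x|^{-1/2}$ are positive strict supersolutions of $-\Delta-u^{p-1}$, and $u=o(|x|^{-1/2})$. Comparison gives $u\le C|x|^{-\eta}+\delta|x|^{-1/2}$ for all $\delta>0$, with $C$ independent of $\delta$.

Thus $u^p\in L^6$ near $0$. The difference between $u$ and the local Newtonian potential of $u^p$ is harmonic in a punctured ball and is $o(|x|^{-1})$. The singularity is therefore removable. ∎

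*Proof of (a).* Lemma 4.1 supplies the hypothesis of Zou's theorem. For completeness we give a short argument by moving planes [GNN]. The lemma implies
$$\limsup_{|x|\to\infty}|x|^2pu^{p-1}\le p\kappa=2-\beta-\beta^2<2.\tag{4.1}$$
On $\Sigma_s=\{x_1>s\}$ define
$$w_s=u(x)-u(2s-x_1,x_2,x_3),\quad\varrho=|x-se_1|,\quad h=\frac{x_1-s}\varrho,\quad Q_s=\Big(pu^{p-1}-\frac2{\varrho^2}\Big)_+.$$
By (4.1), $Q_s$ is bounded and has bounded support, locally uniformly in $s$. For large positive $s$ it vanishes on $\Sigma_s$, since there $|x|\ge\max(s,\varrho)$.

We have $-\Delta h=2\varrho^{-2}h$, and $-\Delta w_s\le(2\varrho^{-2}+Q_s)w_s$ wherever $w_s>0$. The quotient $w_s/h$ tends to $0$ at $se_1$ because $u$ is $C^1$. It tends to $0$ at infinity by the decay of $u$ and $\nabla u$. So for $\delta>0$ the function $f=(w_s-\delta h)_+$ is Lipschitz, has bounded support, and vanishes on $\partial\Sigma_s$. Testing with $f$ gives
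$$\int|\nabla f|^2\le2\int\frac{f^2}{\varrho^2}+\int Q_s(w_s)_+^2.$$
Hardy's inequality in a half-space of $\mathbb R^3$ reads $\int|\nabla f|^2\ge\frac94\int f^2/\varrho^2$. Use it to absorb the first term, apply Sobolev's inequality, and let $\delta\to0$. We obtain
$$c\|(w_s)_+\|_{L^6(\Sigma_s)}^2\le\int_{\Sigma_s} Q_s(w_s)_+^2<\infty$$
with an absolute constant $c>0$. By Hölder's inequality,
$$\|Q_s\|_{L^{3/2}(\Sigma_s\cap\{w_s>0\})}<c\quad\Longrightarrow\quad w_s\le0\text{ in }\Sigma_s.\tag{4.2}$$

In particular $w_s\le0$ for large $s$. Let $s_0$ be the infimum of those $s$ such that $w_{s'}\le0$ for all $s'\ge s$. It is finite, because $u>0$ and $u\to0$ at infinity. If $w_{s_0}\not\equiv0$, then $w_{s_0}<0$ in $\Sigma_{s_0}$ by the strong maximum principle. By dominated convergence, (4.2) then applies for all $s$ near $s_0$, a contradiction. So $w_{s_0}\equiv0$.

Thus $u$ has a plane of symmetry orthogonal to every direction. All these planes contain the barycentre of the compactly supported function $(u-u(0)/2)_+$. Hence $u$ is radial about that point. ∎

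## 5. A periodic profile

Fix $m\ge3$. Let $\mathcal C=\mathbb R^m\times(\mathbb R/2\pi\mathbb Z)$, with variables $(y,t)$. Let $\mathcal X_\gamma$ be the space of continuous functions on $\mathcal C$ that are even in $t$ and have finite norm $\sup(1+|y|)^\gamma|f|$.

The decaying solution of $-\Delta_yw-\omega w_{tt}=f$ is
$$G_\omega f=\int_0^\infty e^{s\Delta_y}e^{s\omega\partial_t^2}f\,ds.$$
With $f^*=\sup_t|f|$, the heat kernel formula gives
$$|G_\omega f|\le C|y|^{2-m}*f^*,\qquad|\nabla_yG_\omega f|\le C|y|^{1-m}*f^*,$$
locally uniformly for complex $\omega$ with $\operatorname{Re}\omega>0$. So for $\gamma>m$ the operator $G_\omega:\mathcal X_\gamma\to\mathcal X_{m-2}$ is bounded and analytic in $\omega$, and $\nabla_yG_\omega$ maps $\mathcal X_\gamma$ into $\mathcal X_{m-1}$.

Moreover $G_\omega:\mathcal X_\gamma\to\mathcal X_{m-2}$ is compact. Indeed, cutting off the data at large $|y|$ changes it by a small operator norm. For data with fixed compact support, compactness follows from local elliptic estimates and the barrier $|y|^{2-m}$.

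**Proposition 5.1.** For every $p<p_m$ close enough to $p_m$, there are $\omega>0$ and a positive $W\in\mathcal X_{m-2}$, radial in $y$, with the following properties.

1. $W=G_\omega(W^p)$.
2. The kernel of $\phi\mapsto\phi-G_\omega(pW^{p-1}\phi)$ in $\mathcal X_{m-2}$ is spanned by $\partial_{y_1}W,\dots,\partial_{y_m}W$.
3. With $J=\int_{\mathcal C}W^{p+1}$,
$$\int_{\mathcal C}\big(|\nabla_yW|^2+\omega W_t^2\big)=J,\qquad\int_{\mathcal C}\omega W_t^2=\Big(1-\frac m\alpha\Big)J.\tag{5.1}$$

*Proof.* Let $U=(1+|y|^2/(m(m-2)))^{-(m-2)/2}$, so that $-\Delta U=U^{p_m}$, and let $Q=p_mU^{p_m-1}$. We use two standard facts (see [BE]).

- The operator $-\Delta-Q$ on $\mathbb R^m$ has exactly one negative eigenvalue $-\omega_0$. It is simple, with a radial, exponentially decaying eigenfunction $\psi$.
- The kernel of $-\Delta-Q$ in $\dot H^1(\mathbb R^m)$ is spanned by the $\partial_iU$ and $Z_0=\frac{m-2}2U+y\cdot\nabla U$.

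The map $\Phi(w,\omega,p)=w-G_\omega(w^p)$ is analytic near $(U,\omega_0,p_m)$ in $\mathcal X_{m-2}\times\mathbb R^2$, because $w^p=U^p\exp(p\log(w/U))$ is analytic with values in $\mathcal X_{m+1}$. Its $w$-derivative at that point is $T_0=I-G_{\omega_0}Q$, which is Fredholm of index zero.

Expanding in a Fourier series in $t$ shows that $\ker T_0$ is spanned by $Z_0$, the $\partial_iU$, and $\zeta=\psi(y)\cos t$. Let $\mathcal X^{\rm rad}\subset\mathcal X_{m-2}$ be the subspace of functions radial in $y$. By the symmetry of $G_{\omega_0}$,
$$T_0(\mathcal X^{\rm rad})=\Big\{f\in\mathcal X^{\rm rad}:\int QZ_0f=\int Q\zeta f=0\Big\}.$$

*Bifurcation.* Let $Y=\{v\in\mathcal X^{\rm rad}:\int QZ_0v=0\}$. For $(v,\rho)\in Y\times\mathbb R$ set
$$\Psi((v,\rho),\omega)=\Phi(U+v,\omega,p_m+\rho).$$
Then $\Psi(0,\omega)=0$ for all $\omega$. At $\omega_0$ the linearization is $(v,\rho)\mapsto T_0v-\rho g_0$, where $g_0=G_{\omega_0}(U^{p_m}\log U)$.

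Since $g_0$ is independent of $t$, we have $\int Q\zeta g_0=0$. On the other hand,
$$\int QZ_0g_0=\int Z_0U^{p_m}\log U=\frac{m-2}{2(p_m+1)}\int U^{p_m+1}\ne0.$$
The last equality follows by differentiating $\int U_\delta^{p_m+1}\log U_\delta$ at $\delta=1$, where $U_\delta=\delta^{(m-2)/2}U(\delta\,\cdot)$. So the linearization has kernel $\mathbb R(\zeta,0)$ and range $\{f:\int Q\zeta f=0\}$. The transversality condition also holds:
$$-\int Q\zeta\ \partial_\omega G_\omega(Q\zeta)\Big|_{\omega=\omega_0}=\int\zeta^2>0.$$

We now argue as in Crandall–Rabinowitz [CR]. Let $z$ range over a closed complement of $(\zeta,0)$ in $Y\times\mathbb R$. The analytic map $(s,z,\omega)\mapsto s^{-1}\Psi(s((\zeta,0)+z),\omega)$ vanishes at $(0,0,\omega_0)$, and its $(z,\omega)$-derivative there is invertible. The implicit function theorem gives an analytic curve $(W_s,\omega(s),p(s))$ of zeros of $\Phi$, with
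$$W_s=U+s\zeta+O(s^2)>0.$$
The same derivative stays invertible along the curve. Hence, for small $s\neq0$, the full derivative $D\Phi$ is injective on a subspace of codimension two in $\mathcal X^{\rm rad}\times\mathbb R^2$. Its kernel in that space therefore has dimension at most two.

*Identities.* Multiply the equation for $W=W_s$ by $W$ and by $y\cdot\nabla_yW$, using cutoffs in $y$ whose radii tend to infinity. The first multiplier gives the first identity in (5.1), and in particular finite energy. The second gives $\int|\nabla_yW|^2=mJ/\alpha$. This proves (5.1).

For small $s\ne0$ we have $W_t\not\equiv0$. So $\alpha>m$, that is, $p(s)<p_m$. Thus small $s>0$ cover an interval of exponents $(p_m-\delta,p_m)$. By analyticity, $p'(s)\ne0$ for small $s>0$.

*Nondegeneracy.* The function $\delta^\beta W(\delta y,t)$ solves the equation with $\omega$ replaced by $\delta^2\omega$. So the kernel of $D\Phi$ in $\mathcal X^{\rm rad}\times\mathbb R^2$ contains
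$$(\partial_sW_s,\ \omega'(s),\ p'(s))\qquad\text{and}\qquad(\beta W+y\cdot\nabla_yW,\ 2\omega,\ 0).$$
Their projections to $\mathbb R^2$ are linearly independent. Hence they span that kernel, and $D_w\Phi$ is injective on $\mathcal X^{\rm rad}$.

The functions with zero spherical means in $y$ form an invariant complement of $\mathcal X^{\rm rad}$. On this complement the kernel of $D_w\Phi$ has dimension $m$ at $s=0$, and hence at most $m$ for small $s$. It contains the $m$ independent functions $\partial_{y_i}W$. This proves property 2. ∎

## 6. Proof of Theorem 2

Put $\tau=m-\frac94$ and $\tau'=m-\frac{17}8$, so that $0<\tau<\tau'<m-2$ and $(p_m-1)\tau\ge3$. Choose $\delta_m$ so small that, for $p_m-\delta_m<p<p_m$, Proposition 5.1 applies and
$$m<\alpha<m+1,\qquad(p-1)\tau\ge\tfrac52.$$
Then $p\tau>m>\tau'+2$. In particular, any $\phi\in\mathcal X_\tau$ with $\phi=G_\omega(pW^{p-1}\phi)$ lies in $\mathcal X_{m-2}$, so property 2 applies to it. Fix such a $p$, and fix $\lambda>0$.

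### 6.1. Reduction by symmetry

Let $q=n-m-1\ge0$. Write the ambient Euclidean space as $\mathbb C\times\mathbb R^{q+1}\times\mathbb R^j$, with $j=m-2$ for the ball and $j=m-1$ for the sphere. We use the coordinates
$$(1-h)\Big(\sqrt{1-|z|^2}\,\cos s\ e^{i\theta},\ \sqrt{1-|z|^2}\,\sin s\ \sigma,\ z\Big),\qquad\sigma\in S^q,\quad 0<s<\frac\pi2.$$
Here $h\ge0$ for the ball, while $h=0$ for the sphere. If $q=0$ we instead take $\sigma=1$ and $|s|<\pi/2$, and drop all terms involving $q$ or $S^q$. The metric is
$$dh^2+(1-h)^2\Big[|dz|^2+\frac{(z\cdot dz)^2}{1-|z|^2}+(1-|z|^2)\big(ds^2+\cos^2\!s\,d\theta^2+\sin^2\!s\ g_{S^q}\big)\Big].\tag{6.1}$$

The orbit $\Gamma_\xi=\{s=\xi,\ z=0,\ h=0\}$ has codimension $m$. The role of the weight in [Z] will be played by $(\cos\xi)^{m+1-\alpha}(\sin\xi)^q$. Its logarithmic derivative is $-F$, where
$$F(\xi)=(m+1-\alpha)\tan\xi-q\cot\xi.$$
Fix a compact interval $\mathcal I$ in the range of $s$ at whose endpoints $F$ has opposite signs.

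For a large integer $K$, we work with continuous functions on $M$ that are invariant under the isometries $z\mapsto-z$, $\theta\mapsto-\theta$ and $\theta\mapsto\theta+2\pi/K$, and under $O(q+1)$ if $q\ge1$. For $\xi\in\mathcal I$ put
$$\varepsilon=\frac{\sqrt\omega\cos\xi}K,\qquad x=(s-\xi,z,h)\in\mathbb R^m,\qquad y=\frac x\varepsilon,\qquad t=K\theta,$$
omitting $h$ for the sphere. Near $\Gamma_\xi$, invariant functions are functions of $(y,t)$. For the ball we extend them evenly in $y_m$. By (6.1), $\varepsilon^2\Delta$ converges to $\Delta_y+\omega\partial_t^2$ on compact subsets of $\mathcal C$.

All limits below are taken as $K\to\infty$ along arbitrary sequences $\xi_K\in\mathcal I$. The resulting estimates are therefore uniform in $\xi$.

### 6.2. The Green operator

Let $d=\operatorname{dist}(\cdot,\Gamma_\xi)$ and $\|f\|_\gamma=\sup_M(1+d/\varepsilon)^\gamma|f|$. Let $\mathcal G=\varepsilon^{-2}(-\Delta+\lambda)^{-1}$, with the Neumann condition in the case of the ball. We need three facts.

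**(G1)** For $0<\gamma<m-2$, we have $\|\mathcal Gf\|_\gamma\le C\|f\|_{\gamma+2}$.

To see this, recall that the kernel of $(-\Delta+\lambda)^{-1}$ is positive and at most $C\operatorname{dist}^{2-n}$. Apply it to $(\varepsilon+d)^{-\gamma-2}$ at a point $P$, and put $r=\varepsilon+d(P)$. The ball $B_{r/2}(P)$ contributes at most $Cr^{-\gamma}$. Since $\gamma+2<m$, we have $\int_{B_R(P)}d^{-\gamma-2}\le CR^{n-\gamma-2}$. So a dyadic shell of radius $R\ge r/2$ contributes at most $CR^{-\gamma}$. Summing proves (G1).

**(G2)** If $\|f_K\|_{\tau'+2}\le C$, then a subsequence of $\mathcal Gf_K$ converges in $C^1_{\rm loc}(\mathcal C)$. If also $f_K\to f$ locally uniformly, the limit is $G_\omega f$.

This follows from (G1), local elliptic estimates, and the uniqueness of decaying solutions.

**(G3)** A sequence that is bounded in $\|\cdot\|_{\tau'}$ and tends to $0$ locally uniformly on $\mathcal C$ tends to $0$ in $\|\cdot\|_\tau$.

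This holds because $\tau<\tau'$.

### 6.3. The projected problem

Let $\chi(x)$ be a fixed radial cutoff with small support, equal to $1$ near $0$. Set
$$V=\chi(x)W(y,t),\qquad Z=\partial_{y_1}W,\qquad\tilde Z=\chi_0(y)Z,\qquad\Lambda(\phi)=\int_{\mathcal C}\tilde Z\phi\,dy\,dt.$$
Here $\chi_0\ge0$ is a radial function in $C_c^\infty(\mathbb R^m)$, chosen so that $\Lambda(Z)>0$. For invariant $\phi$ and $c\in\mathbb R$ define
$$\mathcal F(\phi,c)=\Big(V+\phi-\mathcal G\big((V+\phi)_+^p+c\tilde Z\big),\ \Lambda(\phi)\Big).$$
We use the norm $\|\phi\|_\tau+|c|$ on both the domain and the target.

By (G1)–(G3) and $W=G_\omega(W^p)$, we have $\|\mathcal F(0,0)\|\to0$. By (G1) and $(p-1)\tau\ge2$,
$$\|D\mathcal F(\phi,c)-D\mathcal F(0,0)\|\le C\|\phi\|_\tau^{\min(1,p-1)}\qquad\text{for }\|\phi\|_\tau\le1.$$

We claim that $D\mathcal F(0,0)$ has a uniformly bounded inverse for large $K$. It is a compact perturbation of the identity, so an a priori bound suffices. Suppose instead that $\|\phi_K\|_\tau+|c_K|=1$ and $D\mathcal F(0,0)(\phi_K,c_K)\to0$. The functions
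$$\hat\phi_K=\mathcal G(pV^{p-1}\phi_K+c_K\tilde Z)$$
are bounded in $\|\cdot\|_{\tau'}$, and $\|\phi_K-\hat\phi_K\|_\tau\to0$. By (G2), a subsequence of $(\phi_K,c_K)$ converges locally to a pair $(\phi,c)\in\mathcal X_\tau\times\mathbb R$ with
$$\phi=G_\omega(pW^{p-1}\phi+c\tilde Z),\qquad\Lambda(\phi)=0.$$

Multiply by $pW^{p-1}Z$ and integrate. The integrals converge absolutely because $p\tau>m$. Since $G_\omega$ is symmetric and $G_\omega(pW^{p-1}Z)=Z$, we get $c\Lambda(Z)=0$, so $c=0$. By property 2 and the reflection symmetries, $\phi$ is a multiple of $Z$. Then $\Lambda(\phi)=0$ gives $\phi=0$. Now (G3) gives $\|\hat\phi_K\|_\tau\to0$, which contradicts the normalization. This proves the claim.

By the contraction principle, for large $K$ the map $\mathcal F$ has a unique zero $(\phi,c)$ in a ball of small fixed radius, and $\|\phi\|_\tau+|c|\to0$. For fixed $K$, the space of invariant functions does not depend on $\xi$, while $\mathcal F$, $D\mathcal F$ and the norms depend continuously on $\xi$. By the implicit function theorem and uniqueness, $c=c_K(\xi)$ is continuous.

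The function $v=V+\phi$ satisfies
$$\varepsilon^2(-\Delta v+\lambda v)=v_+^p+c\tilde Z,\qquad\partial_\nu v=0.\tag{6.2}$$
Moreover $\|v\|_\tau\le C$, and $v\to W$ in $C^1_{\rm loc}(\mathcal C)$ by (G2).

### 6.4. Choice of the orbit

Multiply the volume measure of $M$ by a constant of order $\varepsilon^{-m}$, chosen so that for invariant integrands near $\Gamma_\xi$ it becomes $(1+O(\varepsilon|y|))\,dy\,dt$ on $\mathcal C$. Integrals over $M$ below use this measure.

Since $(p+1)\tau>m$, dominated convergence gives $\int v_+^{p+1}\to J$. Testing (6.2) with $v$ gives
$$\varepsilon^2\int(|\nabla v|^2+\lambda v^2)\to J.$$
By (5.1), the local limit $W$ already accounts for all of this energy. Therefore $\varepsilon^2\int v^2\to0$, and
$$\lim_{R\to\infty}\limsup_{K\to\infty}\int_{\{d>R\varepsilon\}}\big(\varepsilon^2|\nabla v|^2+v_+^{p+1}\big)=0.\tag{6.3}$$

The vector field $X=\chi(x)\partial_s$ is tangent to $\partial M$ and bounded in $C^1$. Testing (6.2) with $Xv$ produces no boundary terms, and gives
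$$c\int\tilde Z\,Xv=\int\varepsilon^2\langle\nabla_{\nabla v}X,\nabla v\rangle-\int\Big(\frac{\varepsilon^2(|\nabla v|^2+\lambda v^2)}2-\frac{v_+^{p+1}}{p+1}\Big)\operatorname{div}X.$$
Near $\Gamma_\xi$ we have $\chi=1$, and (6.1) gives
$$\operatorname{div}X=q\cot s-\tan s,\qquad\langle\nabla_{\nabla v}X,\nabla v\rangle=-\tan s\ g^{\theta\theta}v_\theta^2.$$
Locally on $\mathcal C$ we have $\varepsilon Xv\to Z$ and $\varepsilon^2g^{\theta\theta}v_\theta^2\to\omega W_t^2$. Using (6.3) and (5.1), we obtain
$$\frac{c_K(\xi)}\varepsilon\big(\Lambda(Z)+o(1)\big)=-\Big(1-\frac m\alpha\Big)J\tan\xi-\frac J\alpha(q\cot\xi-\tan\xi)+o(1)=\frac J\alpha F(\xi)+o(1).$$

So for large $K$, the continuous function $c_K$ has opposite signs at the endpoints of $\mathcal I$, and it vanishes at some $\xi_K$. For this value, $v=\mathcal G(v_+^p)$ with $v_+\not\equiv0$, so $v>0$. Then $u_K=\varepsilon^{-\beta}v$ is a classical solution of (1.1), and $\max u_K\ge C^{-1}K^\beta\to\infty$. ∎

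**Remark.** For the exponents of Theorem 2, the functions
$$\varepsilon^{-\beta}W\big(x_1/\varepsilon,\dots,x_m/\varepsilon,\ \sqrt\omega\,x_{m+1}/\varepsilon\big)$$
are nonradial positive solutions of (1.2) in $\mathbb R^n$. Their energy in $B_1$ is of order $\varepsilon^{m-\alpha}\to\infty$. Taking $m=3$ shows that the energy bound of Theorem 3 fails just below $p=5$ when $n\ge4$. Taking $m=n-1$ shows that the decay assumption in Zou's theorem, which Theorem 4 removes for $n=3$, cannot be removed for any $n\ge4$.
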